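\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\RE}{\mathsf{RE}}
\newcommand{\qto}{\to_{\mathrm q}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\dfc}{\operatorname{def}}

\title{Pauli rigidity on the tetrahedron and a structural dichotomy for quantum graph homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
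\maketitle

\begin{abstract}
\noindent We classify quantum homomorphism problems according to the graph formed by their constraints. If this graph has no $K_4$ minor, quantum and classical satisfiability coincide and the problem is in $\mathsf P$. For every other graph, the problem is $\RE$-complete. In particular, it is undecidable whether a graph has quantum independence number at least $4$, and whether a planar graph is quantum $3$-colourable. The proof constructs four orthonormal bases whose orthogonality relations force the Pauli relations, and uses them to compress any synchronous game to four questions.
\end{abstract}

\tableofcontents

\section{Introduction}

A quantum homomorphism $F\qto G$ assigns to each vertex of a graph $F$ a projective measurement whose outcomes are the vertices of $G$, in such a way that adjacent vertices never produce non-adjacent outcomes~\cite{MR}. It describes a perfect entangled strategy for two players who claim that $F$ maps homomorphically to $G$. Such a strategy can exist when the claim is false, in which case one speaks of \emph{pseudo-telepathy}. More generally, each vertex of $F$ may have its own set of answers and each edge its own constraint. We call this a \emph{system on $F$}. A system on the clique $K_n$ is a synchronous game with $n$ questions.

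The classical complexity of homomorphism problems is understood from two sides. When the target $G$ is fixed, the dividing line is bipartiteness, by the theorem of Hell and Ne\v{s}et\v{r}il~\cite{HN}. When the constraints are arbitrary and the graph $F$ is restricted, the dividing line is treewidth: bounded treewidth gives a polynomial-time algorithm~\cite{Freuder} and, under a standard complexity assumption, nothing else does~\cite{GSS,Grohe}.

The quantum theory has concentrated on the first side. Following $\mathsf{MIP}^*=\RE$~\cite{JNVWY}, undecidability was established for the target $K_3$~\cite{Ji,Harris,CM}, for larger cliques~\cite{CDVZ,Culf,KN}, and for odd cycles~\cite{CJM}. Ciardo, Hebbeker, Joubert, Krei{\ss}, and Mottet~\cite{CHJKM} added Kneser graphs and several other families from association schemes, through an equality analysis of the theta bound on projective packings, which relax quantum independent sets. These results say which \emph{constraints} make entanglement undecidable. They leave open how the constraints have to be \emph{arranged}.

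On this second side, two things are known. First, bounded treewidth does not ensure decidability. Natarajan and Zhang~\cite{NZ} reduced the number of questions in $\mathsf{MIP}^*=\RE$ to a constant, and Man\v{c}inska, Spaas, Spirig, and Vernooij~\cite{MSSV} deduced that, for some constant $t$, one cannot decide whether the quantum independence number $\alpha_q(G)$ is at least $t$. Second, for parity constraints in which every variable occurs twice, Arkhipov~\cite{Arkhipov} proved that pseudo-telepathy occurs exactly on non-planar graphs. The minimal examples are the magic square and the magic pentagram~\cite{Mermin}, which live on $K_{3,3}$ and $K_5$.

We determine the dividing line for arbitrary constraints. It lies well inside the planar graphs, and it is the same for pseudo-telepathy as for undecidability.

\begin{theorem}\label{thm:main}
Let $F$ be a graph.
\begin{itemize}
\item If $F$ has no $K_4$ minor, then every system on $F$ with a quantum solution has a classical solution. Solvability can be decided in polynomial time, even when $F$ is part of the input.
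\item If $F$ has a $K_4$ minor, then deciding whether a system on $F$ has a quantum solution is $\RE$-complete.
\end{itemize}
\end{theorem}

Recall that $\alpha_q(G)\geq t$ means $K_t\qto\overline G$. Theorem~\ref{thm:main} gives the exact threshold for this parameter.

\begin{corollary}\label{cor:alpha}
Deciding whether $\alpha_q(G)\geq t$ is in $\mathsf P$ for $t\leq3$ and is $\RE$-complete for every fixed $t\geq4$.
\end{corollary}

Hardness on $K_4$ also holds with a constant gap, so the halting problem has a synchronous protocol with perfect completeness and two-bit questions.

\begin{theorem}\label{thm:gap}
There is $\delta>0$ for which it is $\RE$-hard to distinguish synchronous games with four questions that have a perfect finite-dimensional strategy from those of entangled value at most $1-\delta$.
\end{theorem}

Finally, since $K_4$ is planar, the result feeds back into the fixed-target theory.

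\begin{theorem}\label{thm:planar}
Deciding whether a planar graph is quantum $3$-colourable is $\RE$-complete. In particular, some planar graphs have quantum chromatic number $3$ and chromatic number $4$.
\end{theorem}

The proofs rest on one explicit system on $K_4$. It has a quantum solution but no classical one; we know of no earlier such example on $K_4$. Its construction starts from Arkhipov's unsatisfiable parity system and alters it using the measurements of Mermin's pentagram. We show that all of its solutions contain three qubits in a standard position. These qubits let the players choose their own questions, which removes one question from any synchronous game with at least five. The idea of having players sample their own questions is the \emph{introspection} of Natarajan and Wright~\cite{NW}. What is new is that both the rigidity test and the simulated game fit into four measurements.

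Section~\ref{sec:overview} states the intermediate results and explains how they fit together. Complete proofs follow it.

\section{Overview of results and techniques}\label{sec:overview}

Graphs are finite and simple. A \emph{PVM} is a finite family of orthogonal projectors summing to $I$. Hilbert spaces are nonzero and, unless stated otherwise, finite-dimensional. Hardness for $\RE$ refers to computable many-one reductions.

\begin{definition}
A \emph{system} on a graph $F$ consists of a nonempty finite set $D_x$ of \emph{answers} for each vertex $x$ and, for each edge $xy$, a partition of $D_x\times D_y$ into \emph{allowed} and \emph{forbidden} pairs. A \emph{quantum solution} is a family of PVMs $(P_{x,a})_{a\in D_x}$ on a common Hilbert space such that
\[
P_{x,a}P_{y,b}=0\qquad\text{whenever $xy$ is an edge and $(a,b)$ is forbidden.}
\]
A \emph{classical solution} is a quantum solution of dimension one.
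\end{definition}

A quantum homomorphism $F\qto G$ is a quantum solution of the system in which $D_x=V(G)$ and the allowed pairs are the edges of $G$.

\begin{remark}
This is the model of~\cite{MR}, in which $\alpha_q$ and the quantum chromatic number are defined. The \emph{oracular} model, used in~\cite{CHJKM}, also asks that adjacent PVMs commute. The two models agree for $3$-colouring, so Theorem~\ref{thm:planar} holds in both. Corollary~\ref{cor:oracular} gives the oracular treewidth threshold.
\end{remark}

\subsection{The tetrahedral system}

Let $K_4$ have vertices $0,1,2,3$, edge set $E$, and set of perfect matchings $\cM$. For a vertex $i$, let $S_i$ be the set of three edges containing $i$, and let $\Delta_i=E\setminus S_i$ be the opposite triangle. Put $\varepsilon_0=\varepsilon_1=\varepsilon_2=0$ and $\varepsilon_3=1$.

Suppose we try to label the edges with bits so that the labels around each vertex $i$ sum to $\varepsilon_i$. This is impossible, even with operators. If we place a qubit on each edge and let $i$ measure its three qubits in the Fourier basis, only four of the eight outcomes have the right parity. The idea is to replace the other four using the majority function
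\[
q(x)=x_1x_2+x_1x_3+x_2x_3\qquad(x\in\F_2^3).
\]
For $\lambda\in\F_2$ and $a\in\F_2^3$, define a unit vector in $\ell^2(\F_2^3)$ by
\[
\varphi_{\lambda,a}(x)=8^{-1/2}(-1)^{a\cdot x+\lambda q(x)}.
\]
Whenever $\{j,k,l\}=\{1,2,3\}$, it satisfies
\begin{equation}\label{eq:derivative}
\varphi_{\lambda,a}(x+e_j)=(-1)^{a_j+\lambda(x_k+x_l)}\varphi_{\lambda,a}(x).
\end{equation}
At every point $x$, the three exponents in~\eqref{eq:derivative} sum to $a_1+a_2+a_3$, whatever $\lambda$ is. Yet the eight vectors with $a$ of a prescribed parity form a full orthonormal basis. The price is that the label of an edge now depends on $x$. We let the vertices outside each edge report the corresponding coordinate of $x$.

\begin{definition}
The \emph{tetrahedral system} $\cT$ is the following system on $K_4$. An answer at $i$ is a tuple
\[
(z,\lambda,a,m)\in\F_2^{\Delta_i}\times\F_2\times\F_2^{S_i}\times\F_2^{\cM}
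\qquad\text{with}\qquad \sum_{e\in S_i}a_e=\varepsilon_i .
\]
Answers $(z,\lambda,a,m)$ at $i$ and $(z',\lambda',a',m')$ at $j$ are allowed if, for both ways of naming the other two vertices $k,l$,
\begin{align}
z_{kl}&=z'_{kl},\tag{T1}\label{T1}\\
a_{ij}+\lambda(z'_{ik}+z'_{il})&=a'_{ij}+\lambda'(z_{jk}+z_{jl}),\tag{T2}\label{T2}\\
m_{\{ik,jl\}}+m'_{\{ik,jl\}}&=z_{jl}\,z'_{ik}.\tag{T3}\label{T3}
\end{align}
\end{definition}

\begin{proposition}\label{prop:exists}
The system $\cT$ has a quantum solution and no classical solution.
\end{proposition}

The bits $m$ and condition~\eqref{T3} play no part in the classical contradiction. Without them, the construction gives four orthonormal bases of $\mathbb R^{64}$ such that any choice of one vector from each contains an orthogonal pair. Their purpose is to make the bits $z$ commute in every solution, which leads to rigidity.

\begin{theorem}\label{thm:rigid}
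Consider a solution of $\cT$ on a Hilbert space $H$ of any dimension. The algebra generated by its projectors contains operators $X_j,Z_j$, for $j=1,2,3$, that satisfy the Pauli relations of three qubits. Under the resulting identification $H=\ell^2(\F_2^3)\otimes H'$,
\begin{enumerate}
\item the bit $z_{0j}$ is measured by $Z_j$, at both vertices that report it;
\item the value $(\lambda,a)$ at vertex $0$ has projector $\varphi_{\lambda,a}\varphi_{\lambda,a}^*\otimes I$.
\end{enumerate}
\end{theorem}

\subsection{Folding questions}

By Theorem~\ref{thm:rigid}, refining the measurement at vertex $0$ amounts to choosing eight unrelated PVMs on $H'$, one for each value $(\lambda,a)$. We store five questions of a game in these slots. The slots are mutually orthogonal, so they cannot be compared directly. However, by~\eqref{eq:derivative}, two of the vectors $\varphi_{\lambda,a}$ can become parallel when two coordinates of $x$ are fixed. The vertices $1,2,3$ fix such coordinates, so they can carry out the comparisons. Four vertices thus do the work of five.

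\begin{theorem}\label{thm:fold}
Let $n\geq4$. From a system $\cS$ on $K_{n+1}$ one can compute a system $\cS'$ on $K_n$ that has a quantum solution if, and only if, $\cS$ has one.
\end{theorem}

Iterating gives the hard half of Theorem~\ref{thm:main}. The error introduced by folding an approximate solution does not depend on the number of answers, and this gives Theorem~\ref{thm:gap}.

\subsection{Fixed source graphs and planar instances}

Systems allow a different constraint on each edge, whereas graph homomorphisms do not. The distinction disappears when $F$ is a \emph{quantum core}, meaning that all its quantum endomorphisms are quantum automorphisms. Cliques are quantum cores, which gives Corollary~\ref{cor:alpha}. So are the odd graphs studied in~\cite{CDVZ,CHJKM}.

For Theorem~\ref{thm:planar}, the obstacle is that the crossover gadget available to us carries only commuting measurements. Folding removes this obstacle. Once a system lives on $K_4$, its four measurements can be drawn in four disjoint discs and connected without crossings. Crossings are then needed only inside a single measurement or constraint, where everything commutes.

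\subsection{Outlook}

Theorem~\ref{thm:main} is a complete classification for systems. For homomorphisms from a fixed graph, our hardness proof needs the source to be a quantum core, and we do not know whether every graph is equivalent to one.

\begin{question}
Suppose that there is no $K_4$-minor-free graph $F'$ with $F\qto F'$ and $F'\qto F$. Is it $\RE$-complete to decide, given $G$, whether $F\qto G$?
\end{question}

A positive answer would be the mirror image of the quantum Hell--Ne\v{s}et\v{r}il classification proposed in~\cite{CHJKM}.

\section{Preliminaries on measurements and games}

An \emph{involution} is a self-adjoint unitary. If $b$ is a bit computed from the answer at $x$, \emph{the involution of $b$} is $\sum_a(-1)^{b(a)}P_{x,a}$. Suppose that every answer at $x$ allowed together with an answer $c$ at $y$ has $b=\beta$. Then, in a solution, the involution of $b$ acts as $(-1)^\beta$ on the range of $P_{y,c}$. In particular, two bits that are constrained to be equal have the same involution.

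\begin{lemma}\label{lem:switch}
Let $L,A$ be commuting involutions and let $B,R$ be commuting involutions, on a Hilbert space of any dimension. Suppose that, for $\lambda=0,1$, the operator $BR^\lambda$ agrees with $A$ on the $(-1)^\lambda$-eigenspace of $L$. Then $L$ commutes with $B$ and $R$.
\end{lemma}

\begin{proof}
The $(-1)^\lambda$-eigenspace of $L$ is invariant under $A$, hence under the self-adjoint operator $BR^\lambda$. So $L$ commutes with both $B$ and $BR$.
\end{proof}

We need three facts on quantum $3$-colourings. The last is Ji's commutativity gadget~\cite{Ji}; see also~\cite[\S1]{CDVZ}.

\begin{lemma}\label{lem:colour}
In a quantum $3$-colouring,
\begin{enumerate}
\item the PVMs of adjacent vertices commute;
\item on a triangle, the three projectors of each colour sum to $I$;
\item on a triangular prism, all six PVMs commute.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of the first two]
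Let $x\sim y$ and $a\neq a'$. The sum $\sum_bP_{x,a}P_{y,b}P_{x,a'}$ is zero and has at most one nonzero term, so all its terms vanish. Hence $P_{y,b}$ is block diagonal with respect to the PVM at $x$. On a triangle, the three projectors of one colour are orthogonal, and all nine sum to $3I$.
\end{proof}

Quantum solvability is in $\RE$, since in each fixed dimension it is a sentence of the first-order theory of the reals. Our source of hardness is the following.

\begin{theorem}[\cite{CM}]\label{thm:CM}
Deciding whether a graph is quantum $3$-colourable is $\RE$-complete.
\end{theorem}

Let $\|\cdot\|_2$ be the normalised Hilbert--Schmidt norm. The \emph{defect} $\dfc(P)$ of a family of PVMs for a system is the sum of $\|P_{x,a}P_{y,b}\|_2^2$ over all edges and all forbidden pairs. The \emph{game} of a system on $K_n$ sends independent uniform vertices to the two players. It accepts equal answers to equal questions and allowed answers to different questions. If $P$ is played on a maximally entangled state, the players lose with probability $2\dfc(P)/n^2$.

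The next two results are used only for Theorem~\ref{thm:gap}. The first is the gapped hardness of independent set games with a constant number of questions, in our notation.

\begin{theorem}[\cite{NZ,MSSV}]\label{thm:constant}
There are constants $t$ and $\epsilon>0$ for which it is $\RE$-hard to distinguish systems on $K_t$ that have a quantum solution from those for which every family of PVMs has defect greater than $\epsilon$.
\end{theorem}

\begin{theorem}[\cite{Vidick}]\label{thm:vidick}
For every $n$ and $\epsilon>0$ there is $\delta>0$ such that every system on $K_n$ whose game has entangled value greater than $1-\delta$ has a family of PVMs of defect at most $\epsilon$.
\end{theorem}

\section{Pauli rigidity of the tetrahedral system}

\subsection{Four orthonormal bases}

\begin{proof}[Proof of Proposition~\ref{prop:exists}]
In a classical solution, \eqref{T1} makes the four partial vectors $z$ restrictions of one vector in $\F_2^E$. Add up both sides of~\eqref{T2} over all six edges. Vertex $i$ contributes $\varepsilon_i+2\lambda\sum_{e\in S_i}z_e=\varepsilon_i$. This gives $1=0$, a contradiction.

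For the quantum solution, let $x\in\F_2^E$ and define $w_i(x)\in\F_2^{\cM}$ as follows. Its coordinate at a matching $\{e,f\}$ is $x_ex_f$ if $i$ and $0$ lie on the same edge of that matching, and is $0$ otherwise. To the answer $(z,\lambda,a,m)$ at $i$ we assign the unit vector
\begin{equation}\label{eq:vector}
\sum_{x\,:\,x|_{\Delta_i}=z}\varphi_{\lambda,a}(x|_{S_i})\;|x\rangle\otimes|m+w_i(x)\rangle
\ \in\ \ell^2(\F_2^E)\otimes\ell^2(\F_2^{\cM}).
\end{equation}

We first check that the $512$ vectors at $i$ form an orthonormal basis. The map $(x,m)\mapsto(x,m+w_i(x))$ is a permutation, so it suffices to show that the eight vectors $\varphi_{\lambda,a}$ with $a$ of parity $\varepsilon_i$ are orthogonal. For equal $\lambda$, this is orthogonality of characters. For different $\lambda$, the inner product is the average of $(-1)^{b\cdot x+q(x)}$ for some $b$ of even weight. Replacing $x$ by $x+(1,1,1)$ preserves $b\cdot x$ and flips $q(x)$, so the average is zero.

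Now take answers $(z,\lambda,a,m)$ at $i$ and $(z',\lambda',a',m')$ at $j$. Only points $x$ extending both $z$ and $z'$ contribute to the inner product of their vectors. If~\eqref{T1} fails, there is no such point. Otherwise there are two, and they differ only in $x_{ij}$. Such a point contributes exactly when
\[
m+m'=w_i(x)+w_j(x).
\]
The right-hand side has coordinates $0$, $x_{ik}x_{jl}$, and $x_{il}x_{jk}$ at the matchings $\{ij,kl\}$, $\{ik,jl\}$, and $\{il,jk\}$. It does not involve $x_{ij}$. So either both points contribute or neither does, and neither does if~\eqref{T3} fails. If both contribute and~\eqref{T2} fails, then the two contributions cancel by~\eqref{eq:derivative}. Thus forbidden answers receive orthogonal vectors.
\end{proof}

\subsection{Recovering the qubits}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Throughout, $\{i,j,k,l\}=\{0,1,2,3\}$. Let $L_i$ and $A_{ij}$ be the involutions of the bits $\lambda$ and $a_{ij}$ at vertex $i$. By~\eqref{T1}, the two vertices outside an edge $e$ have the same involution $Z_e$ for the bit $z_e$. Put
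\[
R_{ij}=Z_{ik}Z_{il}.
\]
This is the involution of a bit at vertex $j$.

\medskip\noindent\emph{Step 1: the $Z_e$ commute.}
Two edges with a common endpoint lie in a triangle $\Delta_i$, so their involutions come from one PVM. For the disjoint edges $ik$ and $jl$, use Lemma~\ref{lem:switch} with $L=Z_{jl}$ and $R=Z_{ik}$, and with $A$ and $B$ the involutions of $m_{\{ik,jl\}}$ at $i$ and at $j$. Its hypothesis is~\eqref{T3}.

\medskip\noindent\emph{Step 2: an involution $X_e$ on each edge.}
Fix $i\neq j$. For $r\in\F_2$, the involution $O_r=A_{ji}L_j^{\,r}$ comes from the PVM at $j$. For $z\in\F_2^{\Delta_i}$, let $H_z$ be the corresponding joint eigenspace of $(Z_f)_{f\in\Delta_i}$, and put $r(z)=z_{jk}+z_{jl}$. If $\xi$ lies in the range of the answer $(z,\lambda,a,m)$ at $i$, then~\eqref{T2} gives
\begin{equation}\label{eq:edge}
O_{r(z)}R_{ij}^\lambda\,\xi=(-1)^{a_{ij}}\xi .
\end{equation}
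Since $O_{r(z)}$ commutes with $R_{ij}$, it follows that $O_{r(z)}\xi=\pm R_{ij}^\lambda\xi$. By Step~1, this vector lies in $H_z$. Hence $O_{r(z)}$ preserves $H_z$, and we may define an involution $X_{ij}$ by letting it act as $O_{r(z)}$ on each $H_z$.

By construction, $X_{ij}$ commutes with $Z_f$ for $f\in\Delta_i$. It also commutes with $Z_f$ for $f\in\Delta_j$, because this operator preserves each $H_z$ and commutes with each $O_r$. So $X_{ij}$ commutes with $Z_f$ for every edge $f\neq ij$. By~\eqref{eq:edge},
\begin{equation}\label{eq:A}
A_{ij}=X_{ij}R_{ij}^\lambda\qquad\text{on the $(-1)^\lambda$-eigenspace of $L_i$,}
\end{equation}
and Lemma~\ref{lem:switch} shows that $L_i$ commutes with $X_{ij}$ and $R_{ij}$.

The same holds with $i$ and $j$ exchanged. On the joint eigenspace where $L_j=(-1)^{\lambda}$ and $R_{ji}=(-1)^r$, we therefore have $X_{ji}=(-1)^{\lambda r}A_{ji}=O_r=X_{ij}$. Thus $X_{ij}$ depends only on the edge.

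\medskip\noindent\emph{Step 3: all edges have the same commutator.}
Let $C_e=(X_eZ_e)^2$. Fix $i$, and work on an eigenspace of $L_i$. It is invariant under all $X_{ij}$ and $R_{ij}$. We have $R_{il}=Z_{ij}Z_{ik}$, and both $Z_{ik}$ and $R_{ij}$ commute with $X_{ij}$. Hence~\eqref{eq:A} gives
\[
C_{ij}=(X_{ij}R_{il})^2=(A_{ij}R_{il})^2,\qquad\text{and likewise}\qquad C_{ik}=(A_{ik}R_{il})^2 .
\]
The parity condition on answers says that $A_{ij}=\pm A_{il}A_{ik}$. The involution $A_{il}$ commutes with $A_{ik}$ and, by~\eqref{eq:A}, with $R_{il}$. So $C_{ij}=C_{ik}$ on both eigenspaces of $L_i$, and all six operators $C_e$ equal one unitary $C$.

Each $Z_f$ commutes with $C$, since $C=C_e$ for an edge $e\neq f$. On the other hand, conjugation by $X_e$ or $Z_e$ inverts $C_e$. It follows that $C^2=I$, that $C$ commutes with every $X_e$, and that $X_eZ_e=CZ_eX_e$. The expression $C=(X_{ij}R_{il})^2$ shows that $C$ commutes with every $L_i$ as well.

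\medskip\noindent\emph{Step 4: the commutator is $-I$.}
On the $(-1)^\lambda$-eigenspace of $L_i$, we have $X_{ij}=A_{ij}R_{ij}^\lambda$ and $R_{ij}A_{ik}=CA_{ik}R_{ij}$. Since $R_{ij}R_{ik}=R_{il}$,
\[
X_{ij}X_{ik}=C^\lambda A_{ij}A_{ik}R_{il}^\lambda=(-1)^{\varepsilon_i}C^\lambda X_{il}.
\]
The right-hand side is symmetric in $j$ and $k$. So the three involutions $X_e$ with $e\in S_i$ commute, and
\begin{equation}\label{eq:star}
X_{ij}X_{ik}X_{il}=(-1)^{\varepsilon_i}C^\lambda\qquad\text{on the $(-1)^\lambda$-eigenspace of $L_i$.}
\end{equation}
On the subspace where $C=I$, these are the relations of the parity system on $K_4$, and we conclude as in~\cite{Arkhipov}. Vertices $0$ and $1$ give $X_{02}X_{03}=X_{01}=X_{12}X_{13}$, so $X_{12}X_{02}=X_{13}X_{03}$. By the relations at $2$ and $3$, the left side is $X_{23}$ and the right side is $-X_{23}$. This subspace is therefore zero, and $C=-I$.

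\medskip
We have shown that $X_j=X_{0j}$ and $Z_j=Z_{0j}$ satisfy the Pauli relations of three qubits. They lie in the algebra generated by the projectors. So $H=\ell^2(\F_2^3)\otimes H'$, where $X_j$ translates by $e_j$ and $Z_j$ multiplies by $(-1)^{x_j}$. This proves~(1).

By~\eqref{eq:star}, $L_0=X_1X_2X_3$. By~\eqref{eq:A}, the value $(\lambda,a)$ at vertex $0$ corresponds to the subspace on which $L_0=(-1)^\lambda$ and $X_j(Z_kZ_l)^\lambda=(-1)^{a_j}$ for $j=1,2,3$. The last three equations are~\eqref{eq:derivative}, and they determine $\varphi_{\lambda,a}$ up to a scalar. As $a$ has even weight, this vector also satisfies the first equation. This proves~(2).
\end{proof}

\section{Folding synchronous games}

\subsection{The folded system}

Let $\cS$ be a system on $K_{n+1}$, with $n\geq4$. We call its vertices \emph{questions} and name them
\[
000,\quad 011,\quad 101,\quad 110,\quad *,\quad 4,\ \dots,\ n-1 .
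\]
The first four are the vectors of even weight in $\F_2^3$, and the list $4,\dots,n-1$ is empty if $n=4$. Answers to two questions \emph{conflict} if the questions are different and the pair is forbidden in $\cS$, or if the questions are equal and the answers are different.

The system $\cS'$ has vertices $0,\dots,n-1$. An answer of $\cS'$ consists of a \emph{tag} and a \emph{reply}. A part of the tag, called its \emph{address}, selects a question of $\cS$, and the reply is an answer to that question.
\begin{itemize}
\item At vertex $0$, the tag is an answer of $\cT$ and the address is $(\lambda,a)$. It selects $a$ if $\lambda=0$ and $*$ if $\lambda=1$.
\item At vertex $j$, where $\{j,k,l\}=\{1,2,3\}$, the tag is an answer of $\cT$ and the address is $(z_{0k},z_{0l})$. It selects the even vector $a$ with $a_k=z_{0k}$ and $a_l=z_{0l}$.
\item At a vertex $v\geq4$, the tag is a vector $u\in\F_2^3$, which is also the address. It selects $v$.
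\end{itemize}
There are three kinds of constraint. Tags at $0,1,2,3$ must be allowed in $\cT$. A tag $u$ at $v\geq4$ and a tag at $j\in\{1,2,3\}$ must satisfy $u_k=z_{0k}$ for $k\neq j$. Finally, no two replies may conflict.

\subsection{Decoding}

Suppose that each vertex of $\cS'$ is given a PVM on $\ell^2(\F_2^3)\otimes H'$ whose outcomes are pairs (address, reply). We say that these PVMs have \emph{standard addresses} if, after summing over replies, vertex $0$ measures the first tensor factor in the basis $(\varphi_{\lambda,a})$, vertex $j$ measures $(x_k,x_l)$, and each $v\geq4$ measures $x$. Their \emph{conflict} is the sum of $\|PQ\|_2^2$ over all pairs of projectors at different vertices whose replies conflict.

\begin{lemma}\label{lem:decode}
PVMs with standard addresses and conflict $\eta$ yield PVMs for $\cS$ on $H'$ of defect $O(\eta)$, with an absolute implied constant.
\end{lemma}

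\begin{proof}
In this proof all Hilbert--Schmidt norms are normalised by $\dim H'$, which changes only constants. For each question $p$, we choose an address that selects it:
\begin{itemize}
\item for an even vector $a$, the address $(0,a)$ at vertex $0$;
\item for $*$, the address $(1,000)$ at vertex $0$;
\item for $v\geq4$, the address $000$ at vertex $v$.
\end{itemize}
This address has projector $\psi_p\psi_p^*\otimes I$, where $\psi_p$ is $\varphi_{0,a}$, $\varphi_{1,000}$, or $|000\rangle$, respectively. The projector for this address and the reply $\alpha$ therefore has the form
\[
P_{p,\alpha}=\psi_p\psi_p^*\otimes M_{p,\alpha},
\]
where $(M_{p,\alpha})_\alpha$ is a PVM on $H'$. We bound the defect of $M$.

If $v\geq4$ and $p\neq v$, then $|\langle\psi_v,\psi_p\rangle|^2\geq1/8$. Hence $\|M_{v,\alpha}M_{p,\beta}\|_2^2\leq8\|P_{v,\alpha}P_{p,\beta}\|_2^2$, and all these pairs of questions together contribute $O(\eta)$.

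Each of the remaining ten pairs consists of an even vector $a$ and a question $p$ that is another even vector or $*$. In the first case, let $j$ be the coordinate in which $a$ and $p$ agree. In the second, let $j=1$. Let $\Pi$ be the projector onto the two points $x$ with $(x_k,x_l)=(a_k,a_l)$. By~\eqref{eq:derivative}, the two entries of $\Pi\psi_a$ have ratio $(-1)^{a_j}$. So do those of $\Pi\psi_p$; for $p=*$, this uses $a_k+a_l=a_j$. Thus there is a unit vector $\chi$ with
\[
\Pi\psi_a=\tfrac12\chi,\qquad \Pi\psi_p=\pm\tfrac12\chi .
\]
Let $V$ be the isometry $\xi\mapsto\chi\otimes\xi$. Let $N_\alpha$ be the projector at vertex $j$ with address $(a_k,a_l)$ and reply $\alpha$. This address selects the question $a$, and $\sum_\alpha N_\alpha=\Pi\otimes I$. It follows that
\begin{equation}\label{eq:transfer}
\|N_\alpha VM_{s,\beta}\|_2=2\|N_\alpha P_{s,\beta}\|_2\qquad\text{for }s\in\{a,p\}.
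\end{equation}
We have
\[
N_\alpha V-VM_{a,\alpha}=\sum_{\beta\neq\alpha}\bigl(N_\alpha VM_{a,\beta}-N_\beta VM_{a,\alpha}\bigr),
\]
and the operators $N_\alpha VM_{a,\beta}$ are pairwise orthogonal in the Hilbert--Schmidt inner product. Different replies to $a$ conflict, so~\eqref{eq:transfer} with $s=a$ gives
\[
\sum_\alpha\|N_\alpha V-VM_{a,\alpha}\|_2^2=O(\eta).
\]
Summing over the pairs $(\alpha,\beta)$ forbidden for $(a,p)$, we obtain
\[
\sum_{(\alpha,\beta)}\|M_{a,\alpha}M_{p,\beta}\|_2^2
\leq2\sum_{(\alpha,\beta)}\|N_\alpha VM_{p,\beta}\|_2^2+2\sum_\alpha\|N_\alpha V-VM_{a,\alpha}\|_2^2 .
\]
By~\eqref{eq:transfer} with $s=p$, the right-hand side is $O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
Suppose that $M$ is a quantum solution of $\cS$. Measure the tags at $0,1,2,3$ in the bases~\eqref{eq:vector}, and the tag at each $v\geq4$ by reading $(x_{01},x_{02},x_{03})$. These measurements satisfy all constraints on tags. Assign to an answer of $\cS'$ the projector of its tag tensored with $M_{p,\alpha}$, where $p$ is the selected question and $\alpha$ is the reply. For a forbidden pair, the product vanishes in one of the two tensor factors. So this is a quantum solution of $\cS'$.

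Conversely, take a quantum solution of $\cS'$. Its tags at $0,1,2,3$ solve $\cT$. By Theorem~\ref{thm:rigid} and the constraints $u_k=z_{0k}$, the PVMs that record only address and reply have standard addresses. Their conflict is zero, so Lemma~\ref{lem:decode} gives a quantum solution of $\cS$.
\end{proof}

\subsection{Proving Theorem~\ref{thm:main}}

\begin{proof}
Suppose that $F$ has no $K_4$ minor. We may assume that it has at least two vertices. Then $F$ has treewidth at most two and is a spanning subgraph of a \emph{$2$-tree}, that is, a graph built from an edge by repeatedly joining a new vertex to both ends of an existing edge~\cite{Diestel}.

Given a quantum solution, we choose answers $a_x$ in the order of this construction, so that $P_{x,a_x}P_{y,a_y}\neq0$ on every edge of the $2$-tree. This is possible on the first edge, because all the products sum to $I$. When $z$ is joined to $x$ and $y$, we have
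\[
0\neq P_{x,a_x}P_{y,a_y}=\sum_cP_{x,a_x}P_{z,c}P_{y,a_y},
\]
and we take for $a_z$ the index of a nonzero term. The chosen answers form a classical solution. Classical solvability in treewidth two is in $\mathsf P$ by dynamic programming~\cite{Freuder}.

For the second part, $3$-colouring a graph with $N\geq4$ vertices is a system on $K_N$ in which the non-edges allow all pairs. Applying Theorem~\ref{thm:fold} a total of $N-4$ times gives an equivalent system on $K_4$. By Theorem~\ref{thm:CM}, the problem on $K_4$ is $\RE$-complete.

Now let $F$ have a $K_4$ minor, with connected branch sets $B_0,\dots,B_3$, and take a system on $K_4$. Give each vertex of $B_i$ the answer set of $i$. Impose equality on the edges inside $B_i$, and the constraint of $ij$ on the edges between $B_i$ and $B_j$. Give all other vertices a single answer that is always allowed. Equality constraints force equal PVMs, so the two systems are quantum solvable together.
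\end{proof}

\subsection{Preserving a constant gap}

\begin{lemma}\label{lem:robust}
For every $n\geq4$ and $\epsilon>0$ there is $\delta>0$ such that, for every system $\cS$ on $K_{n+1}$, PVMs of defect at most $\delta$ for $\cS'$ yield PVMs of defect at most $\epsilon$ for $\cS$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples whose defects for $\cS'$ tend to zero. After tensoring with $\C^8$, all dimensions are multiples of $8$. Fix a nonprincipal ultrafilter, and let $o(1)$ refer to limits along it.

The constraints on tags do not depend on $\cS$. So the tags satisfy them exactly in the tracial ultraproduct of the matrix algebras, which is a finite factor. By Theorem~\ref{thm:rigid}, this factor contains a unital copy of $M_8(\C)$ in which the addresses are standard. Any two unital embeddings of $M_8(\C)$ in a finite factor are unitarily conjugate, and unitaries in the ultraproduct lift to sequences of unitaries. We can therefore write each Hilbert space as $\ell^2(\F_2^3)\otimes H'$ so that every address projector $T$ satisfies $\|T-T'\|_2=o(1)$, where $T'$ is its standard version.

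Keep only addresses and replies. The resulting conflict is $o(1)$. For each address, $T$ is a sum of orthogonal reply projectors $P_\alpha$. Add or remove subspaces of total relative dimension $o(1)$ so that $T$ and $T'$ have equal rank. Projectors of equal rank at distance $o(1)$ are conjugate by a unitary $U$ with $\|U-I\|_2=o(1)$. Conjugate the $P_\alpha$ by $U$, and note that
\[
\sum_\alpha\|UP_\alpha U^*-P_\alpha\|_2^2=\sum_\alpha\|[U-I,P_\alpha]\|_2^2\leq4\|U-I\|_2^2 .
\]
Each vertex has at most eight addresses. We have thus replaced each PVM $(P_a)$ by a PVM $(P'_a)$ with standard addresses and $\sum_a\|P_a-P'_a\|_2^2=o(1)$, however many replies there are.

For any PVM $(Q_b)$, we have $\sum_{a,b}\|(P_a-P'_a)Q_b\|_2^2=\sum_a\|P_a-P'_a\|_2^2$. So the conflict is still $o(1)$. Lemma~\ref{lem:decode} now gives PVMs for $\cS$ of defect $o(1)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
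Start from Theorem~\ref{thm:constant}, where we may assume $t\geq4$, and fold $t-4$ times. Quantum solutions are preserved by Theorem~\ref{thm:fold}. Since $t$ is a constant, Lemma~\ref{lem:robust} shows that, in the negative case, every family of PVMs for the resulting system on $K_4$ has defect greater than a positive constant. Theorem~\ref{thm:vidick} then bounds the entangled value away from $1$.
\end{proof}

\section{Applications to graph homomorphism}

\subsection{Cliques and other quantum cores}

A graph $F$ is a \emph{quantum core} if every quantum homomorphism $U\colon F\qto F$ satisfies $\sum_xU_{x,y}=I$ for all $y$, and $U_{x,y}U_{x',y'}=0$ whenever $x\not\sim x'$ and $y\sim y'$. The following argument extends the reduction from synchronous games to independent sets in~\cite{MRV}.

\begin{proposition}\label{prop:core}
Let $F$ be a quantum core. Deciding whether $F\qto G$, given $G$, is in $\mathsf P$ if $F$ has no $K_4$ minor and is $\RE$-complete otherwise.
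\end{proposition}

\begin{proof}
The first case is part of Theorem~\ref{thm:main}. For the second, take a system on $F$. Let $G$ have the vertices $(y,a)$ with $a\in D_y$, and join $(y,a)$ to $(y',a')$ if $y\sim y'$ and $(a,a')$ is allowed. A quantum solution of the system is a quantum homomorphism $F\qto G$.

Conversely, let $P\colon F\qto G$. Then $U_{x,y}=\sum_aP_{x,(y,a)}$ defines a quantum homomorphism $F\qto F$. Put $Q_{y,a}=\sum_xP_{x,(y,a)}$. For fixed $y$, the projectors $P_{x,(y,a)}$ sum to $I$, so they are orthogonal and $(Q_{y,a})_a$ is a PVM. Let $y\sim y'$, and let $(a,a')$ be forbidden. The product $P_{x,(y,a)}P_{x',(y',a')}$ vanishes for $x\sim x'$ because $P$ is a homomorphism, and for $x\not\sim x'$ because $U_{x,y}U_{x',y'}=0$. Hence $Q$ is a quantum solution, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alpha}]
Let $U\colon K_t\qto K_t$. For each $y$, the projectors $U_{x,y}$ are orthogonal, and all $t^2$ projectors sum to $tI$. So $\sum_xU_{x,y}=I$. The second condition is automatic, as $x\not\sim x'$ means $x=x'$. Thus $K_t$ is a quantum core, and it has a $K_4$ minor exactly when $t\geq4$.
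\end{proof}

The quantum endomorphisms of an odd graph are direct sums of classical automorphisms~\cite{CDVZ}. So Proposition~\ref{prop:core} applies to odd graphs too. For example, the Petersen graph is $\RE$-complete as a source, just as it is as a target~\cite{CHJKM}.

\subsection{The oracular model}

Given a system on $K_4$, define its \emph{subdivision} as follows. Delete the six edges. For every forbidden pair $(a,b)$ of an edge $xy$, add a path $x,p,p',y$, where $p$ and $p'$ have Boolean answers. Require that $p$ answers $1$ exactly when $x$ answers $a$, that $p'$ answers $1$ exactly when $y$ answers $b$, and that $p$ and $p'$ do not both answer $1$.

\begin{corollary}\label{cor:oracular}
Oracular quantum solvability is in $\mathsf P$ for systems on graphs of treewidth at most two. It is $\RE$-complete for systems on planar graphs of treewidth at most three.
\end{corollary}

\begin{proof}
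Oracular solvability lies between classical and quantum solvability, so the first claim follows from Theorem~\ref{thm:main}. In a solution of the subdivision, $P_{p,1}=P_{x,a}$ and $P_{p',1}=P_{y,b}$, and these two projectors are orthogonal. So the subdivision is equivalent to the original system, and all its solutions are oracular. Its graph is planar and has treewidth at most three.
\end{proof}

\subsection{Planar quantum $3$-colouring}

We first make the crossover gadget of~\cite{GJS} sound for quantum colourings by inserting Ji's prisms into four of its faces.

\begin{lemma}\label{lem:cross}
There is a plane graph with terminals $t_0,t_1,t_2,t_3$, in this order on its outer face, such that:
\begin{enumerate}
\item every $3$-colouring of the terminals in which opposite terminals agree extends to the graph;
\item in every quantum $3$-colouring, opposite terminals have equal PVMs, and the PVMs of $t_0$ and $t_1$ commute.
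\end{enumerate}
\end{lemma}

\begin{proof}
Indices are taken modulo $4$. Start with a wheel with centre $c$ and rim $r_0,r_1,r_2,r_3$. Add the triangles $r_it_is_i$ and the edges $s_it_{i+1}$. Inside each quadrilateral face $r_is_it_{i+1}r_{i+1}$, draw a triangular prism, and identify two opposite corners of one of its quadrilateral faces with $s_i$ and $r_{i+1}$. Any two colours on these corners extend to the prism.

For~(1), suppose first that all terminals have the colour $\gamma$. Give $c$ the colour $\gamma$, colour the rim properly, and give $s_i$ the colour of $r_{i+1}$. Suppose instead that the terminals use two colours. Give $r_i$ the colour of $t_{i+1}$, and give the third colour to $c$ and to all $s_i$.

For~(2), we use Lemma~\ref{lem:colour}. Opposite rim vertices have equal PVMs, and any two consecutive rim vertices generate the algebra of the whole wheel, which is commutative. The PVM of $s_i$ commutes with those of $r_i$ and $r_{i+1}$, hence with the wheel. The PVM of $t_i$ is determined by those of $r_i$ and $s_i$, so it commutes with the wheel too.

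Restrict to a joint eigenspace of the wheel, and let $\gamma$ be the colour of $c$ there. No $r_i$ has the colour $\gamma$, so
\[
P_{t_{i+1},\gamma}\leq I-P_{s_i,\gamma}=P_{t_i,\gamma}.
\]
Going around the cycle shows that the four projectors $P_{t_i,\gamma}$ are equal. On their orthogonal complement, $t_i$ must have the colour of $r_{i+1}$. Both assertions follow.
\end{proof}

We encode a bit by a pair of vertices. The bit is $1$ if their colours are equal and $0$ otherwise.

\begin{lemma}\label{lem:disc}
For every nonempty $R\subseteq\{0,1\}^k$, with $k\geq1$, one can compute a plane graph with $k$ consecutive pairs of terminals on its outer face such that:
\begin{enumerate}
\item every colouring of the terminals that encodes a member of $R$ extends to a $3$-colouring;
\item in every quantum $3$-colouring, the terminals have commuting PVMs, and each of their nonzero joint eigenspaces encodes a member of $R$.
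\end{enumerate}
\end{lemma}

\begin{proof}
The colourings of $2k$ terminals that encode members of $R$ form a relation invariant under permutations of the colours. Every polymorphism of $K_3$ is a projection followed by such a permutation, so this relation is primitive-positive definable in $K_3$; see~\cite{BKW}. Equality is expressed by $K_4$ minus an edge. Hence there is a graph $\Gamma$, not necessarily planar, whose $3$-colourings restrict to exactly this relation on $2k$ distinct vertices. It can be found by exhaustive search.

In a disc, draw one chord for each vertex of $\Gamma$, so that any two chords cross, no three meet at a point, and the chords of the terminals start on the boundary in the required order. Replace each crossing by the gadget of Lemma~\ref{lem:cross}. Along each chord, identify the facing terminals of consecutive gadgets. For each edge of $\Gamma$, join two consecutive terminals of the gadget where the corresponding chords cross. The result is a plane graph. Its terminals are the first vertices on the terminal chords.

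Every $3$-colouring of $\Gamma$ extends to this graph, which gives~(1). In a quantum $3$-colouring, each chord carries one PVM, and any two of these commute. They form a direct sum of classical $3$-colourings of $\Gamma$, which gives~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Take a system on $K_4$ and draw its subdivision in the plane. We view it as a set of Boolean constraints on the bits $p,p'$. Each path imposes that its two bits are not both $1$. Each original vertex $x$ with at least one path imposes that its neighbouring bits are the ones determined by some answer in $D_x$. Every bit occurs in exactly two constraints, and the incidence graph is planar.

Replace each constraint by the graph of Lemma~\ref{lem:disc}, ordering its bits as in the drawing. For each bit, glue the two pairs of terminals that encode it, respecting the embedding. The encoded value does not depend on the order within a pair. Call the resulting planar graph $G$.

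Suppose that the system has a quantum solution. Colour a pair of terminals $(1,1)$ where its bit is $1$ and $(1,2)$ where its bit is $0$. The bits of any one constraint commute. On each of their joint eigenspaces, extend the colouring classically by Lemma~\ref{lem:disc}(1). This gives a quantum $3$-colouring of $G$.

Conversely, take a quantum $3$-colouring of $G$. A pair of terminals $s,t$ defines the projector $\sum_\gamma P_{s,\gamma}P_{t,\gamma}$, which is the same for both constraints containing the bit. By Lemma~\ref{lem:disc}(2), the bits around $x$ commute, and each of their joint eigenspaces agrees with some answer in $D_x$. Choose one such answer for each eigenspace. This defines a PVM at $x$ in which the projector of an answer $a$ equals the projector of every bit that tests for $a$. A vertex without paths can be given any PVM. The constraints on the paths make forbidden answers orthogonal, so the system has a quantum solution.

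By Theorem~\ref{thm:main}, planar quantum $3$-colourability is $\RE$-complete. Since classical $3$-colourability is decidable, some planar graph is quantum $3$-colourable but not $3$-colourable. Its chromatic number is $4$ by the four colour theorem. Its quantum chromatic number is $3$, since quantum $2$-colourable graphs are bipartite~\cite{MR}.
\end{proof}

\end{document}
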